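\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}
\newcommand\bL{\mathbf L}
\newcommand\bN{\mathbf N}
\newcommand\bQ{\mathbf Q}
\newcommand\bS{\mathbf S}
\newcommand\bU{\mathbf U}
\newcommand\bX{\mathbf X}
\newcommand\bY{\mathbf Y}
\newcommand\hL{\widehat\Lambda}
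\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Dual polarized deformations of $(K3)^{[n]}$\\ and their linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $V$ be a complex vector space of dimension $6$. A generic Lagrangian subspace $A\subset\wedge^3V$ determines an EPW-sextic $Y_A\subset\PP(V)$ and a double cover $f_A\colon X_A\to Y_A$. Put $L_A:=f_A^*\cO(1)$. O'Grady~\cite{og2} showed that the pairs $(X_A,L_A)$ form a locally complete family of deformations of $(K3)^{[2]}$ with a polarization of square $2$, and that $Y_{A^\bot}$ is the projective dual of $Y_A$. The main theorem of~\cite{og3} compares the periods of the two covers. On the open set $\mathbb{LG}(\wedge^3V)^{00}$ where both are smooth, it reads
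\begin{equation}\label{ogrady}
\cP(A^\bot)=\overline r\circ\cP(A),
\end{equation}
where $\overline r$ is an explicit involution of the period space. By the Torelli Theorem one may read this backwards: two generic polarized $4$-folds whose periods are exchanged by $\overline r$ have dual linear systems, and each parametrizes singular divisors on the other. We prove that this statement holds for deformations of $(K3)^{[n]}$ in every dimension, degree and divisibility, and at every point of the period space.

The analogue of $\overline r$ is known. It was noticed by Apostolov~\cite{apo} in special cases, and Proposition~(3.9) of~\cite{bbbf} gives it in general. It matches the moduli spaces of polarized manifolds of dimension $2n$ and degree $2m-2$ birationally with those of dimension $2m$ and degree $2n-2$. Debarre, in the discussion around Remark~(3.24) of~\cite{deb}, points out that a complete strange duality would also require a canonical duality between the spaces of sections. This is what we construct. For moduli spaces of sheaves on a $K3$ surface the question is Le Potier's strange duality, formulated in Subsection~(5.3) of~\cite{og1} and proved in many cases by Marian and Oprea~\cite{mo2}. Those manifolds have Picard number at least $2$, so they fill only a countable union of divisors in the $20$-dimensional period space. In another direction, $X_A$ and $X_{A^\bot}$ were shown to be derived equivalent in~\cite{kk}.

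We now give the definitions. Let $\hL:=U^4\oplus(-E_8)^2$ be the Mukai lattice. Let $v,w\in\hL$ be primitive vectors with
\begin{equation}
v^2=2n-2,\qquad w^2=2m-2,\qquad (v,w)=0,\qquad n,m\ge2.
\end{equation}
The lattice $\ZZ v\oplus\ZZ w$ need not be saturated. Set $\Lambda:=\{v,w\}^\bot$ and
\begin{align}
\cD&:=\{[x]\in\PP(\Lambda\otimes\CC)\mid (x,x)=0,\ (x,\overline x)>0\},\\
\Gamma&:=\{g\in O(\hL)\mid gv=\pm v,\ gw=\pm w\}.
\end{align}
A deformation $X$ of $(K3)^{[n]}$ carries a canonical $O(\hL)$-orbit of primitive embeddings $H^2(X;\ZZ)\hookrightarrow\hL$, see Section~(9) of~\cite{ma2}. Let $L$ be a nef line-bundle on $X$. A {\it $(v,w)$-marking} of $(X,L)$ is an embedding $\psi$ in this orbit with image $v^\bot$ and with $\psi(c_1(L))=w$. Its {\it period} is $\psi(H^{2,0}(X))\in\cD$. Every pair with $L$ primitive, nef and big has such a marking for suitable $v,w$. An element $g\in\Gamma$ acts by $\psi\mapsto\pm g\psi$, the sign being the one that sends $c_1(L)$ to $w$.

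A {\it dual couple} consists of a $(v,w)$-marked pair $(X,L)$ and a $(w,v)$-marked pair $(X',L')$ with the same period. Thus $\dim X=2n$ and $\dim X'=2m$. Every point of $\cD$ is the period of a dual couple, and every marked pair belongs to one. Our main result is the following.

\begin{thm}\label{main}
Let $v,w$ be as above. To every dual couple $(X,L)$, $(X',L')$ one can attach a section $\theta\in H^0(X\times X',L\boxtimes L')$, well-defined up to scalars, so that the following hold.
\begin{itemize}
\item[(1)] The tensor $\theta$ is non-degenerate, i.e.~it defines an isomorphism
\begin{equation}
H^0(X',L')^\vee\overset{\sim}{\longrightarrow}H^0(X,L).
\end{equation}
\item[(2)] The line $\CC\theta$ varies holomorphically in families of dual couples. It does not change if an element of $\Gamma$ is applied to both markings.
\item[(3)] For every $y\in X'$ the section $\theta(\cdot,y)$ vanishes to order at least $2$ at some point of $X$. The same holds with $X$ and $X'$ exchanged.
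\item[(4)] If $(X,L)=(X_A,L_A)$ with $A$ generic, then $(X',L')\cong(X_{A^\bot},L_{A^\bot})$, and $\theta$ is the pull-back of the equation of the incidence divisor in $\PP(V)\times\PP(V^\vee)$.
\end{itemize}
\end{thm}

In geometric terms, the linear system $|L'|$ maps $X'$ to the discriminant in $|L|$. If $L$ is very ample this is the projective dual variety of $X$. Item~(4) gives~(\ref{ogrady}), which is not used in the proof. Thus O'Grady's theorem is recovered as the case $n=m=2$.

The proof has three steps. First we treat the periods for which $X$ and $X'$ are moduli spaces of stable objects on a $K3$ surface. There $\theta$ is a determinant, and we invert it by means of the Grothendieck trace on a derived Quot scheme. The use of Quot schemes for strange duality is due to Belkale~\cite{bel} and Marian--Oprea~\cite{mo1}. Theirs are finite; ours are not, and we control their unstable points by a theorem of Halpern-Leistner~\cite{hl2}. Secondly we show that these sections are independent of the $K3$ surface and are holomorphic along a countable dense set of hypersurfaces in $\cD$. The third step reaches the remaining periods, for which there is no $K3$ surface. We prove that $\Gamma$-invariant compatible sections of a vector-bundle on such a set of hypersurfaces always come from a holomorphic section on $\cD$. The argument rests on the pseudoconcavity of arithmetic quotients, an idea of Andreotti and Grauert~\cite{ag}.

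Section~(\ref{periods}) collects what we need about $\cD$. Section~(\ref{couples}) contains the first two steps, and the last section contains the third.
\vskip 2mm\noindent
{\bf Notation:} We work over $\CC$. Derived schemes and stacks are in boldface. For families of objects on a surface, $\RHom$ is taken relative to the parameter space.

\section{The period map and the lattice $\Lambda$}\label{periods}

\subsection{The period map}

For $a\in\hL$ write $a=sv+tw+a_\Lambda$ with $a_\Lambda\in\Lambda\otimes\QQ$. Let $\Pi\subset\hL$ be the set of $a$ for which $0\le s,t\le1$. We have $v^2w^2a_\Lambda\in\Lambda$ and
\begin{equation}\label{circle}
(a,v+w-a)=s(1-s)v^2+t(1-t)w^2-a_\Lambda^2 .
\end{equation}
If $a$ is orthogonal to a point of $\cD$, then $a_\Lambda^2<0$ or $a_\Lambda=0$.

The positive cone of a deformation of $(K3)^{[n]}$ is cut into chambers by integral $(1,1)$-classes whose squares are negative and bounded below in terms of $n$~\cite{bht,mon}. Each chamber is the K\"ahler cone of a marked manifold with the same period, see Section~(5) of~\cite{ma2}. Together with surjectivity of the period map, this shows that every $\omega\in\cD$ is the period of a dual couple.

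We fix $R\ge2$ such that $-R$ is a lower bound as above for both $n$ and $m$, and such that
\begin{equation}\label{bound}
(v^2w^2a_\Lambda)^2\ge-R\quad\text{for all $a\in\Pi$ with $a^2\ge-2$.}
\end{equation}
A vector $a\in\Lambda$ is {\it short} if $-R\le a^2<0$, and then $\cD\cap a^\bot$ is a {\it wall}. The walls are locally finite; let $\cD^0$ be the complement of their union. Over $\cD^0$ both $L$ and $L'$ are ample.

Two marked pairs with the same period in $\cD^0$ are uniquely isomorphic. Indeed the composite of the markings is a parallel transport operator by Theorem~(9.8) of~\cite{ma2}, so the Torelli Theorem (Theorem~(1.3) of~\cite{ma2}) applies. Uniqueness holds because automorphisms of these manifolds act faithfully on $H^2$.

By Kawamata--Viehweg vanishing and Riemann--Roch~\cite{egl}, for every dual couple $L$ and $L'$ have no higher cohomology and
\begin{equation}\label{rr}
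h^0(X,L)=h^0(X',L')=\binom{n+m}{n}.
\end{equation}

\begin{lmm}
There is a $\Gamma$-equivariant holomorphic bundle of algebras $\cM$ on $\cD$ with the following property. If $(\pi\colon\mathcal X\to\mathcal B,\cL)$ is the deformation space of a $(v,w)$-marked pair, with $\mathcal B\subset\cD$ a small ball, then $\cM|_{\mathcal B}=\End(\pi_*\cL)$.
\end{lmm}

\begin{proof}
On the central fiber a power of $\cL$ is base-point free, and its sections lift. Hence $\cL$ is relatively semiample, and all $\pi_*\cL^k$ are locally free and commute with base change. Taking Proj gives a flat family of polarized varieties with trivial canonical bundle and canonical singularities, with the same $\pi_*\cL$.

Given two such families, their relative space of isomorphisms is finite over the base, by the Matsusaka--Mumford theorem for canonical singularities (Chapter~(8) of~\cite{vie}). The Torelli Theorem provides a canonical section of it over $\cD^0$. The section extends across the walls because the base is normal. These isomorphisms define $\cM$ and the action of $\Gamma$.
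\end{proof}

Let $\cM'$ be the analogous bundle for $(w,v)$-marked pairs and let $\cV:=\Hom(\cM,\cM')$. A non-degenerate $\theta\in H^0(L)\otimes H^0(L')$ defines an anti-isomorphism of algebras $\varphi\in\cV_\omega$ by the rule
\begin{equation}\label{anti}
(g\otimes1)\theta=(1\otimes\varphi(g))\theta .
\end{equation}
By Skolem--Noether every anti-isomorphism arises from a unique line $\CC\theta$, and this correspondence is holomorphic.

\subsection{Hyperplanes in $\cD$}

A {\it real hyperplane} is a subset $\cD\cap e^\bot$ with $e\in\Lambda\otimes\RR$ and $e^2<0$. It is a smooth hypersurface. The conormal vectors of the real hyperplanes through a point form a real structure on the cotangent space at that point.

Let $\cH$ be the set of hyperplanes $\cD\cap f^\bot$, other than walls, where
\begin{equation}\label{effe}
f\in\hL,\qquad f^2=0,\qquad (f,v)=1 .
\end{equation}
The set $\cH$ is $\Gamma$-invariant.

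\begin{lmm}\label{dense}
The set $\cH$ is dense in the space of real hyperplanes.
\end{lmm}

\begin{proof}
Fix one $f$ as in~(\ref{effe}). Given $e$, scale it so that $w+e$ is isotropic. Approximate the line $\RR(w+e)$ by a line $\RR g$, where $g\in v^\bot$ is integral and isotropic and $(f,g)\ne0$. Choose an integral $x\in\{v,g\}^\bot$ with $x^2\neq0$. For $k\in\ZZ$ the vectors
\[
f+k\bigl((f,g)x-(f,x)g\bigr)-\tfrac12k^2x^2(f,g)g
\]
satisfy~(\ref{effe}), and their lines tend to $\RR g$. Removing the discrete set of walls does not affect density.
\end{proof}

\section{Dual couples of moduli spaces}\label{couples}

In this section we construct a holomorphic section of $\cV$ on each $H\in\cH$. We realize the dual couples with period in $H$ as moduli spaces on a $K3$ surface, for a stability condition whose central charge is close to
\[
Z_0:=(v+iw,\cdot).
\]

\subsection{The section $\theta$}

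Let $S$ be a projective $K3$ surface and $N(S)\subset H^*(S;\ZZ)$ its algebraic Mukai lattice. The Mukai pairing is $-\chi$. Consider the maps $Z=(\alpha+i\beta,\cdot)$ where $\alpha,\beta\in N(S)\otimes\RR$ span a positive plane. They form two connected components. Let $P^+(S)$ be the one containing $\exp(i\kappa)$ for ample $\kappa$, and let $P^+_0(S)\subset P^+(S)$ be the set of $Z$ vanishing on no $(-2)$-class. By Bridgeland~\cite{bri}, the distinguished component $\Stab^\dagger(S)$ is a Galois cover of $P_0^+(S)$. Its deck transformations are autoequivalences acting trivially on cohomology.

Suppose that $H^*(S;\ZZ)$ is identified with $\hL$ so that $H^{2,0}(S)=\omega\in\cD$. Let $\sigma\in\Stab^\dagger(S)$ satisfy $Z(v)\in\RR_{>0}$, $Z(w)\in i\RR_{>0}$ and
\begin{itemize}
\item[(M1)] if $a\in N(S)$ and $a^2\ge-2$, then $Z(a)$ lies in neither of the open segments $(0,Z(v))$, $(0,Z(w))$.
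\end{itemize}
Then semistable objects of class $v$ or $w$ are stable. Let $X$ be the moduli space of those of class $v$ and phase $0$. Let $X'$ be the moduli space of those of class $w$ and phase $1/2$.

For $E\in X$ and $F\in X'$, Serre duality shows that $\RHom(E,F)$ has cohomology only in degrees $0$ and $1$. Its Euler characteristic is $0$. So if $\cE,\cF$ are the (twisted) universal families, $\det\RHom(\cE,\cF)^{-1}$ is an untwisted line-bundle with a canonical section. Since $H^1(\cO_X)=0$ we may write
\begin{equation}\label{theta}
\det\RHom(\cE,\cF)^{-1}=L\boxtimes L',\qquad\theta\in H^0(X,L)\otimes H^0(X',L').
\end{equation}

We use the following results of Bayer and Macr\`\i~\cite{bm1,bm2}. The space $X$ is a projective deformation of $(K3)^{[n]}$. Mukai's map $v^\bot\to H^2(X;\ZZ)$ is a Hodge isometry whose inverse lies in the canonical orbit. If its sign is chosen so that $w\mapsto c_1(L)$, it sends $\beta$ to an ample class. The same holds for $X'$, with $v\mapsto c_1(L')$ and with $\alpha$ in place of $\beta$.

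\begin{dfn}
The data above form a {\rm model} of $\omega$ if $\alpha,\beta$ are rational and, besides {\rm(M1)}, the following hold:
\begin{itemize}
\item[{\rm(M2)}] $L$ and $L'$ are nef;
\item[{\rm(M3)}] $(a,v+w-a)>0$ for all $a\in N(S)$ with $0<\Re Z(a)<Z(v)$ and $0\le\Im Z(a)\le\Im Z(w)$.
\end{itemize}
The model is {\rm standard} if $\omega\in\cD^0$ and $Z=Z_0$.
\end{dfn}

A model gives a dual couple with period $\omega$. If $\omega\in\cD^0$ and $Z=Z_0$ the three conditions are automatic: (M1) follows from~(\ref{bound}), (M2) from the ampleness just recalled, and (M3) from~(\ref{circle}).

\begin{prp}\label{nondeg}
For every model the tensor~(\ref{theta}) is non-degenerate.
\end{prp}

\subsection{Proof of Proposition~(\ref{nondeg})}

We work in the abelian category of objects with phases in $(-1/2,1/2]$. Every $F\in X'$ is a simple object of this category. We use the derived stack of perfect complexes on $S$~\cite{tv}, whose tangent complex at $E$ is $\RHom(E,E)[1]$.

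Let $\bX,\bX'$ be its open substacks corresponding to $X,X'$. The truncation of $\bX$ is a $\mathbb G_m$-gerbe over $X$. It is smooth, and its obstruction bundle is trivial of rank one. Hence the homotopy sheaves of $\cO_{\bX}$ are $\pi_0=\cO$ and $\pi_1\cong\cO$. Since $H^1(L)=H^2(L)=0$, for any line-bundle $\bL$ on $\bX$ which restricts to $L$ we get
\begin{equation}\label{trunc}
H^0(\bX,\bL)=H^0(X,L).
\end{equation}
The same holds for $\bX'$, and also after taking the product with an affine scheme.

Let $\bU\supset\bX$ be the stack of objects $E$ of class $v$, with phases in $(-1/2,1/2)$, all of whose subobjects satisfy $\Im Z\le\Im Z(w)$. These conditions bound the Harder--Narasimhan polygon from above. Thus $\bU$ is an open substack of finite type (see~\cite{toda}), and it is quasi-smooth. For $F\in X'$ the complex $\RHom(\cE,F)$ on $\bU$ still has amplitude $[0,1]$ and rank $0$. Hence $\bL_F:=\det\RHom(\cE,F)^{-1}$ has a canonical section $\theta_F$, which restricts to $\theta(\cdot,F)$ on $X$.

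\begin{lmm}\label{quant}
The line-bundles $\bL_F$ are all isomorphic, and the restriction map $H^0(\bU,\bL_F)\to H^0(X,L)$ is bijective.
\end{lmm}

\begin{proof}
Fix $F_*\in X'$. The determinant line-bundle on $\bU\times X'$ defines a map from $\bU$ to the derived Picard scheme of $X'$, rigidified at $F_*$. The bundle $\bL_F\otimes\bL_{F_*}^{-1}$ is a pull-back under this map. Since $H^1(\cO_{X'})=0$, each component of the Picard scheme has a single point, so all line-bundles on it are trivial. This proves the first statement.

The Harder--Narasimhan filtrations define a finite $\Theta$-stratification of $\bU$, with open stratum $\bX$~\cite{hl1}. We remove the other strata one at a time, using Proposition~(2.1.3) of~\cite{hl2} in the following form. Let $i$ be the inclusion of a closed derived $\Theta$-stratum $\bS$, with signs chosen so that the conormal complex has positive weights. If $G$ is a bounded coherent complex and $i^!G$ has negative weights, then removing $\bS$ does not change $R\Gamma(G)$.

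In our case $\bS$ is a stack of filtered objects $E_1\subset\dots\subset E_k=E$. The group $\mathbb G_m$ acts on the factors $G_j=E_j/E_{j-1}$ with weights $\lambda_1>\dots>\lambda_k$. The normal complex at a split object is
\[
\mathcal N=\bigoplus_{j<l}\RHom(G_j,G_l)[1].
\]
Both $\bS$ and $\bU$ are quasi-smooth. So $i^!\bL_F$ is a shifted line-bundle, and its weight is that of $\bL_F\otimes\det\mathcal N$. Let $a_j$ be the class of $E_j$. The weights of $\bL_F$ and of $\det\mathcal N$ are respectively
\[
-\sum_{j<k}(\lambda_j-\lambda_{j+1})(a_j,w),\qquad
-\sum_{j<k}(\lambda_j-\lambda_{j+1})(a_j,v-a_j).
\]
By definition of $\bU$, Condition (M3) applies to each $a_j$ with $j<k$. Hence the sum of the two weights is negative.
\end{proof}

The next lemma is a derived version of the classical formula for the trace of a transition determinant, compare~\cite{ss}.

\begin{lmm}\label{residue}
Let $\bY$ be a quasi-smooth closed derived subscheme of a projective space, of virtual dimension $0$, with dualizing line-bundle $K$. Let $\cR$ be a perfect complex on $\bY$ of amplitude $[0,1]$ and rank $0$, and let $\delta$ be the canonical section of $\det\cR^{-1}$. Suppose that $\cR$ has a section whose derived zero-locus is one reduced point $q$. Then for $\eta\in H^0(\bY,K\otimes\det\cR)$ we have $\Tr(\delta\eta)\ne0$ if and only if $\eta(q)\neq0$.
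\end{lmm}

\begin{proof}
Write $\cR$ as a map $d$ between two vector-bundles of rank $k$. The given section is a section $z$ of the first bundle together with a null-homotopy of $dz$. Consider
\[
W:=\{(d,z)\in \mathrm{Mat}_{k\times k}\times\CC^k\mid dz=0\},\qquad W_0:=\{z=0\}\subset W .
\]
Then $W$ is a complete intersection of dimension $k^2$, and $W_0$ is a smooth component of it. By Cramer's rule, multiplication by $\det d$ factors as
\[
\cO_W\longrightarrow\cO_{W_0}\overset{\gamma}{\longrightarrow}\cO_W .
\]
By linkage of complete intersections, $R\mathcal Hom(\cO_{W_0},\cO_W)$ is the free $\cO_{W_0}$-module generated by $\gamma$.

Our data define a map $g\colon\bY\to[W/GL_k\times GL_k]$ with $g^*\cO_{W_0}=\CC_q$. Thus $\delta$ factors through a map $g^*\gamma\colon\CC_q\to\det\cR^{-1}$.

Near $q$ lift $g$ to a map to $W$. By base change, its cotangent complex at $q$ is that of the inclusion of a point in $W_0$. So this map is quasi-smooth near $q$, and in particular of finite Tor-dimension. Therefore $g^*$ commutes with the $R\mathcal Hom$ above, and $g^*\gamma$ generates the one-dimensional space $\Hom(\CC_q,\det\cR^{-1})$. It follows that $\eta\circ g^*\gamma\in\Hom(\CC_q,K)$ is non-zero exactly when $\eta(q)\neq0$. Duality identifies $\Hom(\CC_q,K)$ with $\CC$ and sends this element to $\Tr(\delta\eta)$.
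\end{proof}

We now prove the proposition. Let $N_0$ be the number in~(\ref{rr}). Choose $F_1,\dots,F_{N_0}\in X'$ and a basis $\eta_1,\dots,\eta_{N_0}$ of $H^0(L')$ such that $\eta_j(F_i)\ne0$ exactly when $i=j$. Put $\bL:=\bL_{F_*}$. By Lemma~(\ref{quant}) we may view the $\theta_{F_i}$ as sections of $\bL$, and it suffices to show that they are linearly independent on $\bU$. We will construct a bilinear pairing between $H^0(\bU,\bL)$ and $H^0(L')$ such that
\begin{equation}\label{diag}
\langle\theta_{F_i},\eta_j\rangle\neq0\iff i=j .
\end{equation}

{\it A complete curve of extensions.} The triples $(E,F,[\xi])$ with $0\ne\xi\in\Ext^1(F,E)$ form a scheme which is projective over $X\times X'$. Its image is the zero-set of $\theta$. It surjects onto $X'$, because every section of the non-trivial bundle $L$ has a zero. Take an irreducible component which surjects onto $X'$, and in it an irreducible curve meeting the fibers over all the $F_i$. Let $T$ be the normalization of the curve. Since $T$ has trivial Brauer group, we get a family $\cC$ on $T$ of non-split extensions
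\[
0\to E_t\to C_t\to F_t\to0,
\]
and points $t_i\in T$ with $F_{t_i}=F_i$.

A subobject of $C_t$ is an extension of a subobject of $F_t$ by a subobject of $E_t$, so it satisfies $\Im Z\le\Im Z(w)$. A subobject of phase $1/2$ would split the extension. Hence every subobject of $C_t$ of class $v$ belongs to $\bU$.

{\it The Quot scheme.} The complex $\RHom(\cC,\cF)$ on $T\times\bX'$ has amplitude $[0,1]$. Let $\bQ$ be the complement of the zero-section in its total space. Thus $\bQ$ parametrizes non-zero maps $C_t\to F$. These maps are surjective, and their kernels define a morphism $\bQ\to\bU$.

The truncation of $\bQ$ is the projectivization of a twisted coherent sheaf on $T\times X'$, so it is projective. Among the line-bundles $\det\RHom(G,\cF)$, for $G\in D^b(S)$, there is one which is ample on $X'$ and one which is ample relative to $T\times X'$. Hence $\bQ$ has an ample line-bundle and embeds in some $\PP^k\times T$.

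The relative tangent complex of $p\colon\bQ\to T$ is $\RHom(\cE,\cF)$, where $\cE$ is the universal kernel. So $p$ is quasi-smooth of virtual relative dimension $0$. By Grothendieck's formula (Chapter~(9), Section~(7) of~\cite{gr}) its dualizing complex is
\[
K_p=\det\RHom(\cE,\cF)^{-1}.
\]
The triangle $\cE\to\cC\to\cF$ shows that $K_p\otimes\bL^{-1}$ is the pull-back of the following line-bundle on $T\times\bX'$:
\begin{align*}
\bN:={}&\det\RHom(\cC,\cF)^{-1}\otimes\det\RHom(\cF,\cF)\\
&\otimes\det\RHom(\cC,F_*)\otimes\det\RHom(\cF,F_*)^{-1}.
\end{align*}
Scalar automorphisms of $\cF$ act trivially on $\bN$, so its truncation descends to $T\times X'$. It is trivial on $T\times\{F_*\}$. On $\{t\}\times X'$ the second factor is the canonical bundle of $X'$, which is trivial. By Serre duality the fourth factor is $\det\RHom(F_*,\cF)\cong\det\RHom(F_t,\cF)$. What remains is $\det\RHom(E_t,\cF)^{-1}=L'$. Thus the truncation of $\bN$ is $\cO_T\boxtimes L'$.

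{\it The pairing.} Let $s\in H^0(\bU,\bL)$ and $\eta\in H^0(L')$. Over an affine open $T_0\subset T$, the section $\eta$ has a unique lift $\widetilde\eta$ to $\bN$, by~(\ref{trunc}). The functions $\Tr_p(s\widetilde\eta)\in\cO(T_0)$ therefore glue to a regular function on $T$. This function is constant, and we define $\langle s,\eta\rangle$ to be its value.

The trace commutes with base change, so we may compute $\langle\theta_{F_i},\eta_j\rangle$ on the derived fiber $\bY$ of $p$ over $t_i$. This fiber contains the point $q_i\colon C_{t_i}\to F_i$. The composition $\cE\to C_{t_i}\to F_i$ is a section of $\cR:=\RHom(\cE,F_i)$ on $\bY$. Its derived zero-locus parametrizes quotients $C_{t_i}\to F$ together with a factorization of $q_i$ through $F$. The resulting map $F\to F_i$ is an isomorphism, so the zero-locus is the reduced point $q_i$. Now Lemma~(\ref{residue}) gives~(\ref{diag}).\qed

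\subsection{Singular points of the theta divisors}

\begin{prp}\label{sing}
Consider a standard model and let $F\in X'$. Then $\theta(\cdot,F)$ vanishes to order at least $2$ at some $E\in X$. If $n=2$ one can choose $E$ so that $\theta$ itself vanishes to order at least $2$ at $(E,F)$. The same holds with $X$ and $X'$ exchanged.
\end{prp}

\begin{proof}
Let $B=\sum B_k\colon\hL\otimes\CC\to H^*(X;\CC)$ be the linear map sending the class of an object $G$ to the Chern character of $\RHom(G,\cE)$. Here $B_k$ has degree $2k$, and $ch(\cE)$ is normalized as in~\cite{ma1} by the exponential of a rational class of degree $2$. We use Markman's theorem~\cite{ma1} in the form given in Section~(2) of~\cite{ob}, where twisted families and Bridgeland stability are allowed: a complex isometry $g$ between the Mukai lattices of two moduli spaces, matching their Mukai vectors, induces an isomorphism of graded cohomology rings which preserves integrals and sends $B(x)$ to $B(gx)$.

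Let $\cG:=\RHom(F,\cE)[2]$. Locally it is a square matrix, placed in degrees $-1$ and $0$, with determinant $\theta(\cdot,F)$. Its normalized Chern character is $B(w)$, and $B_1(w)=h:=c_1(L)$.

Let $n\geq3$, and suppose that $\theta(\cdot,F)$ cuts out a smooth divisor. Then $\cG$ is a twisted line-bundle on this ample divisor. The Lefschetz Theorem and Grothendieck--Riemann--Roch give
\[
B(w)=e^c\,(h+h^3/24+\cdots),\qquad c\in H^2(X;\QQ).
\]
The class $B_2(w)=ch$ is invariant under the isometries fixing $v$ and $w$. Multiplication by $h$ is injective on $H^2$, so $c\in\QQ h$. Thus $B_3(w)=\mu h^3$ with $\mu>0$. The group $O(v^\bot\otimes\CC)$ is transitive on vectors of square $w^2$. By homogeneity we get
\[
x^2\,B_3(x)=\mu\,w^2\,B_1(x)^3\qquad\text{for all }x\in v^\bot\otimes\CC .
\]
It follows that the cube of the symplectic form is zero, which is false.

Now let $n=2$. It suffices to find a point where the matrix has corank at least $2$. By Porteous' formula it is enough to show that $\int_X(c_2^2-c_1c_3)(\cG)\ne0$. This number is unchanged by twisting $\cG$, and by Markman's theorem it depends only on $m$.

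We compute it on $S^{[2]}$, where $S$ has a very ample divisor $D$ with $D^2=2m$. Take for $F$ the derived dual of $I_{\{p_1,\dots,p_m\}}(D)$, shifted by one. Then
\[
[\cG]=[\cO(D)^{[2]}]-\sum_i[\cO_{Y_i}]-2[\cO],
\]
where $Y_i\cong Bl_{p_i}S$ parametrizes the subschemes containing $p_i$. Let $y$ be the class of $Y_i$, let $e$ be the class of its exceptional curve, and write $c(\cO(D)^{[2]})=1+h+\xi$. Then
\[
c_1=h,\qquad c_2=\xi+my,\qquad c_3=m(hy+e).
\]
The class $\xi$ is represented by the subschemes of a curve in $|D|$, and $h$ restricts to $D-e$ on $Y_i$. Hence
\[
\xi^2=m(2m-1),\quad \xi y=0,\quad y^2=1,\quad h^2y=2m-1,\quad he=1.
\]
We get $c_2^2-c_1c_3=m(m-1)\neq0$.

The same arguments apply to $\RHom(E,\cF)[1]$ on $X'$.
\end{proof}

\subsection{Extension of $\theta$ across the walls}

\begin{lmm}\label{indep}
Let $H\in\cH$ and $\omega\in H\cap\cD^0$. Then $\omega$ has a standard model. The element $\varphi(\omega)\in\cV_\omega$ defined by~(\ref{theta}) and~(\ref{anti}) depends only on $\omega$, and $\omega\mapsto\varphi(\omega)$ is $\Gamma$-equivariant.
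\end{lmm}

\begin{proof}
Let $H=\cD\cap f^\bot$. The vectors $v,f$ span a hyperbolic plane, whose orthogonal complement is the $K3$ lattice. So $\omega$ is the period of a $K3$ surface $S$. It is projective because $N(S)$ contains the positive plane spanned by $v,w$. After composing the identification with $-\mathrm{Id}_{H^2(S)}$ if necessary, we have $Z_0\in P^+(S)$. Since $\omega\in\cD^0$ we have $Z_0\in P_0^+(S)$. This gives a standard model.

Two standard models are related by a Hodge isometry preserving $P^+$. Such an isometry is induced by a derived equivalence which preserves $\Stab^\dagger$, see~\cite{har}. After composing with a deck transformation, the equivalence matches the two stability conditions. It then identifies the marked moduli spaces and the sections $\theta$.

This also proves equivariance for elements of $\Gamma$ fixing $v$ and $w$. The element $-1$ acts trivially, so it remains to consider $g$ with $gv=v$ and $gw=-w$. Derived duality preserves $\Stab^\dagger$~\cite{bm2}. Combined with $g$, it turns a standard model of $\omega$ into one of $g\omega$, whose stable objects are $E^\vee$ and $F^\vee[1]$. Finally
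\[
\RHom(E^\vee,F^\vee[1])\cong\RHom(E,F)^\vee[-1],
\]
and a matrix has the same determinant as its transpose.
\end{proof}

\begin{lmm}\label{family}
Let $\cD\cap f^\bot\in\cH$. Let $\Lambda_1\subset\Lambda\cap f^\bot$ be a primitive sublattice of signature $(2,k)$, and let $\cD_1:=\cD\cap\PP(\Lambda_1\otimes\CC)$. Suppose that $\omega_0\in\cD_1$ is orthogonal to no short vector of $\Lambda_1$. Then near $\omega_0$ there is a holomorphic section of $\cV|_{\cD_1}$ which equals $\varphi$ at the points of $\cD^0$.
\end{lmm}

\begin{proof}
Let $N:=\Lambda_1^\bot\subset\hL$; it contains $v,w,f$. Let $\omega$ range over a small neighborhood of $\omega_0$ in $\cD_1$. Let $Z=(\alpha+i\beta,\cdot)$ range over a small convex neighborhood of $Z_0$, subject to $\alpha,\beta\in N\otimes\RR$ and $(\alpha,w)=(\beta,v)=0$.

Let $\Sigma$ be the set of $a\in\hL$ with the following two properties. First, $a^2\geq-2$ or $a^2\ge(a,v+w)$. Secondly, for some $\omega$ and $Z$ as above, $a\perp\omega$ and $Z(a)$ lies in the closed rectangle with sides $Z(v),Z(w)$. The orthogonal complement of $\omega,\alpha,\beta$ is negative definite, so $\Sigma$ is finite. After shrinking the neighborhoods we have $\Sigma\subset\Pi\cap\omega_0^\bot$. By~(\ref{circle}), the only elements of $\Sigma$ with $a^2\geq(a,v+w)$ are $0,v,w,v+w$. Hence (M3) holds for all our $\omega$ and $Z$.

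Let $a\in\Sigma\setminus\ZZ v$. By~(\ref{bound}) and the hypothesis on $\omega_0$, we have $a\notin\QQ v+\Lambda_1\otimes\QQ$. So $(\beta,a)\ne0$ for generic $\beta$. Fix a generic rational $Z$ close to $Z_0$ and put $Z_t:=(1-t)Z_0+tZ$. Then $\Im Z_t(a)\neq0$ for $0<t\le1$. Likewise $\Re Z_t(a)\ne0$ for $a\in\Sigma\setminus\ZZ w$. Therefore
\begin{equation}\label{segment}
\text{$Z_t$ satisfies (M1) and vanishes on no $(-2)$-class in $\omega^\bot$}
\end{equation}
for $0<t\le1$. If $\omega\in\cD^0$, this holds also for $t=0$.

Next we construct a family. Write $\hL=\langle v,f\rangle\oplus\Lambda_{K3}$, the first summand playing the role of $H^0\oplus H^4$. Up to the action of $GL_2^+(\RR)$ we have $Z=\exp(b+i\kappa)$, with $b,\kappa\in(N\cap\Lambda_{K3})\otimes\QQ$. Since $Z$ is generic we may assume that:
\begin{itemize}
\item[(a)] $\kappa$ is orthogonal to no $(-2)$-vector of $\Lambda_{K3}\cap\omega_0^\bot$ (no such vector lies in $\Lambda_1$);
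\item[(b)] for $u\ge1$, no non-zero vector of square at least $-2$ in the dual lattice $N^\vee$ is orthogonal to $\exp(b+iu\kappa)$.
\end{itemize}
Each condition excludes a locally finite union of hypersurfaces in the space of $(b,\kappa)$.

By~(a) there is a projective family of $K3$ surfaces over a smooth variety $\mathcal B$, locally isomorphic to $(\cD_1,\omega_0)$ via the period map, on which $N\cap\Lambda_{K3}$ consists of line-bundles and $\kappa$ is ample. By~(b), Bridgeland's construction gives on each fiber a stability condition in $\Stab^\dagger$ with central charge $\exp(b+iu\kappa)$, for every $u\geq1$. For large $u$ these form a stability condition over $\mathcal B$, by Theorem~(24.1) of~\cite{fam}. The class of a stable object on any fiber projects to a non-zero vector of $N^\vee$ of square at least $-2$. So by~(b) the support property holds along the ray, uniformly over $\mathcal B$. By the deformation theorem, Theorem~(22.2) of~\cite{fam}, we have a stability condition over $\mathcal B$ for $u=1$ too. The relative moduli spaces of classes $v$ and $w$ are then proper over $\mathcal B$ (Theorem~(21.24) of~\cite{fam}) and smooth over $\mathcal B$ (Theorem~(1.4) of~\cite{per}).

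By~(\ref{segment}), on each fiber near $\omega_0$ the path $Z_t$ lifts to $\Stab^\dagger$, and the two moduli spaces do not change along it. Letting $t\to0$, we see that $L$ and $L'$ are limits of ample classes. Thus each fiber is a model. If $\omega\in\cD^0$, its moduli spaces are those of a standard model. The section~(\ref{theta}) is defined on the whole family, and it is non-degenerate on every fiber by Proposition~(\ref{nondeg}). It gives the required section of $\cV$.
\end{proof}

\begin{prp}\label{hyper}
Let $H\in\cH$. Then $\varphi|_{H\cap\cD^0}$ extends to a holomorphic section $\varphi_H$ of $\cV|_H$.
\end{prp}

\begin{proof}
Let $H=\cD\cap f^\bot$ and $\Lambda_H:=\Lambda\cap f^\bot$. Lemma~(\ref{family}) with $\Lambda_1=\Lambda_H$ shows that $\varphi$ is holomorphic on $H\cap\cD^0$. By Riemann's extension theorem it remains to bound $\varphi$ near a point $\omega_0\in H$ lying on a wall.

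Let $\ell>R$ be a prime. The quadratic space $\Lambda_H/\ell\Lambda_H$ has dimension $21$, so it contains a totally isotropic subspace of dimension $3$. A basis of this subspace can be lifted to vectors of $\Lambda_H$ whose directions approximate any three given directions. In the saturation of their span all squares are divisible by $\ell$. Hence the $3$-dimensional subspaces of $\Lambda_H\otimes\RR$ spanned by primitive sublattices without short vectors are dense.

Since $H$ is not a wall, there is a subspace $J\subset\Lambda_H\otimes\RR$ of signature $(2,1)$ such that the curve $\cD\cap\PP(J\otimes\CC)$ contains $\omega_0$ and lies in no wall. Choose a small closed disc $\Delta$ around $\omega_0$ in this curve, with $\partial\Delta\subset\cD^0$. For $g\in O(\Lambda_H\otimes\RR)$ near the identity, $g\,\partial\Delta$ stays in a fixed compact subset of $H\cap\cD^0$.

For a dense set of such $g$, the space $gJ$ is spanned by a primitive sublattice without short vectors. By Lemma~(\ref{family}), $\varphi$ then extends holomorphically to $g\Delta$. The maximum principle, in a local trivialization of $\cV$, bounds it there independently of $g$. The corresponding points $g\omega_0$ are dense in a neighborhood of $\omega_0$ in $H$, so we get the required bound.
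\end{proof}

\section{Proof of Theorem~(\ref{main})}

So far $\varphi$ is defined on a dense subset of $\cD$ of measure zero, and we do not know that it is continuous there. We will show that invariance under $\Gamma$ forces it to be locally bounded. From this we will deduce that it extends holomorphically to $\cD$.

\subsection{Gluing sections given on hyperplanes}

\begin{prp}\label{glue}
Let $\cV$ be any $\Gamma$-equivariant holomorphic vector-bundle on $\cD$. Let $\{\varphi_H\}_{H\in\cH}$ be a $\Gamma$-invariant collection of holomorphic sections of the bundles $\cV|_H$. Suppose that $\varphi_H=\varphi_{H'}$ on $H\cap H'\cap\cD^0$ for all $H,H'$. Then there is a unique holomorphic section of $\cV$ on $\cD$ which restricts to $\varphi_H$ for every $H$.
\end{prp}

\begin{proof}
Uniqueness follows from Lemma~(\ref{dense}). For existence we replace $\cD$ by one of its two components, and $\Gamma$ by a subgroup of finite index acting freely on it. By Baily--Borel, $M:=\Gamma\backslash\cD$ is open in a projective variety $\overline M\subset\PP^k$, and its complement has dimension at most $1$. We give $M$ the Fubini--Study metric and choose a $\Gamma$-invariant hermitian metric on $\cV$. The first two steps show that the $\varphi_H$ are uniformly bounded near any given $\omega_0\in\cD$.

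{\it Step 1: an interior maximum.} Choose homogeneous coordinates such that $\{z_0=z_1=0\}$ contains the image of $\omega_0$ and is disjoint from $\overline M\setminus M$. Put
\[
\rho:=(|z_0|^2+|z_1|^2)/\|z\|^2 .
\]
Fix $\rho_0>0$ so small that $\{\rho\le\rho_0\}$ is a compact subset of $M$. We view $\rho$ also as a function on $\cD$.

Let $H\in\cH$. Since $H$ is rational, its quotient by its stabilizer maps properly to $M$. Hence $(\rho_0-\rho)\|\varphi_H\|$ attains a maximum $\mu_H$ on $H\cap\{\rho\le\rho_0\}$, say at $x$. Our aim is to bound $\mu_H$, so we assume $\mu_H>0$. We claim that
\begin{equation}\label{interior}
\rho_0-\rho(x)\geq c
\end{equation}
for a constant $c>0$ independent of $H$.

To prove this we may suppose $\rho(x)\ge\rho_0/2$. As $\dim H=19$, there is a unit vector $\xi\in T_xH$ killed by $\partial\rho$ and by the differential of $[z_0:z_1]$. On $\xi$ the Levi form of $\log\rho$ equals $-1$. So the Levi form of $\log(\rho_0-\rho)$ equals $\rho/(\rho_0-\rho)$. The Levi form of $\log\|\varphi_H\|$ is at least $-C$, where $C>0$ depends only on the curvature of $\cV$ over $\{\rho\le\rho_0\}$. Since $x$ is a maximum we get $\rho/(\rho_0-\rho)\le C$ at $x$. This gives~(\ref{interior}).

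{\it Step 2: comparison with finitely many hyperplanes.} Translating $H$ by $\Gamma$ does not change $\mu_H$. So we may assume that $x$ lies in a fixed compact set $\Omega\subset\cD$. The pairs consisting of a point of $\Omega$ and a real hyperplane through it form a compact set. Hence the Cauchy estimates on these hyperplanes are uniform.

We have $\|\varphi_H(x)\|\geq\mu_H/\rho_0$. By~(\ref{interior}) we also have $\|\varphi_H\|\le2\mu_H/c$ on a ball of fixed radius around $x$. Therefore there is a small $\epsilon>0$, independent of $H$, such that
\begin{equation}\label{lower}
\|\varphi_H(y)\|\geq\mu_H/(2\rho_0)\qquad\text{for $y\in H$ with $d(x,y)<\epsilon$.}
\end{equation}

Let $l$ be the number of walls which meet the $\epsilon$-neighborhood $\Omega_\epsilon$ of $\Omega$. Consider any $x\in\Omega$ and any real hyperplane $H\ni x$. By Lemma~(\ref{dense}) there are $H_0,\dots,H_l\in\cH$ such that:
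\begin{itemize}
\item[(a)] each $H_i$ meets $H$ transversally at a point at distance less than $\epsilon$ from $x$;
\item[(b)] for $i\ne j$ the equations of $H,H_i,H_j$ are linearly independent.
\end{itemize}
These conditions are open in $(x,H)$. By compactness, the $H_i$ can always be taken from one finite subset $\cH_0\subset\cH$.

If a wall contains an open piece of $H\cap H_i$, its equation is a combination of those of $H$ and $H_i$. If $H\in\cH$, then $H$ is not a wall, so by~(b) each wall does this for at most one $i$. Hence for some $i$ there is a point $y\in H\cap H_i\cap\cD^0$ with $d(x,y)<\epsilon$. At this point $\varphi_H=\varphi_{H_i}$, and~(\ref{lower}) gives
\[
\mu_H\le2\rho_0\max_{H'\in\cH_0}\ \sup_{H'\cap\Omega_\epsilon}\|\varphi_{H'}\| .
\]
The right-hand side is finite and independent of $H$. Thus the $\varphi_H$ are uniformly bounded on the neighborhood $\{\rho<\rho_0/2\}$ of $\omega_0$.

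{\it Step 3: holomorphic extension.} Take a small ball in $\cD^0$ and trivialize $\cV$ on it. The $\varphi_H$ define a bounded function $\varphi$ on a dense subset of the ball. On a smaller ball they are uniformly Lipschitz, by the Cauchy estimates.

Let $x\in H$ and $x'\in H'$ be close to each other. By Lemma~(\ref{dense}) there is an $H''\in\cH$ which passes within $d(x,x')$ of $x$, and whose angles with $H$ and $H'$ are bounded below by a fixed constant. It meets $H$ and $H'$ at points at distance $O(d(x,x'))$ from $x$. Moving from $x$ to $x'$ along $H$, $H''$ and $H'$, we get
\[
|\varphi(x)-\varphi(x')|=O(d(x,x')).
\]
So $\varphi$ extends to a locally Lipschitz section on $\cD^0$.

Passing to the limit, we see that $\varphi$ is holomorphic along every real hyperplane. The tangent spaces of the real hyperplanes through a point span the tangent space of $\cD$. So $\overline\partial\varphi=0$ wherever $\varphi$ is differentiable, that is, almost everywhere. A Lipschitz function with this property is holomorphic. By Step~2, $\varphi$ is locally bounded near the walls, and hence it extends to $\cD$. It equals $\varphi_H$ on $H$ because $H\cap\cD^0$ is dense in $H$.
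\end{proof}

\subsection{The proof}

By Lemma~(\ref{indep}) and Propositions~(\ref{hyper}) and~(\ref{glue}), $\varphi$ extends to a holomorphic section of $\Hom(\cM,\cM')$ on all of $\cD$. By uniqueness the extension is $\Gamma$-invariant. It is a unital anti-homomorphism of algebras on a dense set, hence everywhere. The fibers of $\cM$ and $\cM'$ are matrix algebras of the same size by~(\ref{rr}). Therefore $\varphi$ is an anti-isomorphism at every point of $\cD$. We define $\theta$ by~(\ref{anti}). This proves Items~(1) and~(2).

Let $\mathcal X\to\mathcal B$ and $\mathcal X'\to\mathcal B$ be the deformation spaces of the two members of a dual couple. Consider the points $(x,y)\in\mathcal X\times_{\mathcal B}\mathcal X'$ such that $\theta(\cdot,y)$ vanishes to order at least $2$ at $x$. They form a closed set, whose image in $\mathcal X'$ is closed by properness. By Proposition~(\ref{sing}) the image contains the fibers over a dense subset of $\mathcal B$. So it is all of $\mathcal X'$. Together with the symmetric statement, this proves Item~(3). When $m=2$, the same argument shows that for every $x\in X$ there is a $y\in X'$ such that $\theta$ vanishes to order at least $2$ at $(x,y)$.

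Finally let $n=m=2$. Up to isometry, $w$ and $v$ lie in two orthogonal hyperbolic planes of $\hL$. Let $e_1$ and $e_2$ be the $(-2)$-vectors orthogonal to them in these planes. The isometry exchanging $(w,e_1)$ with $(v,e_2)$ turns $(w,v)$-markings into $(v,w)$-markings. On $\Lambda$ it exchanges $e_1,e_2$ and fixes their orthogonal complement, so it is the involution $r$ of~\cite{og3}. Hence for every dual couple
\begin{equation}\label{erre}
\cP(X',L')=\overline r\circ\cP(X,L).
\end{equation}

Let $(X,L)=(X_A,L_A)$ with $A$ generic. The period map of double EPW-sextics is dominant~\cite{og2}. So by~(\ref{erre}) and the Torelli Theorem, $(X',L')$ is a generic double EPW-sextic too. By Item~(1), the map $y\mapsto[\theta(\cdot,y)]$ is then the natural double cover of an irreducible sextic
\[
Y'\subset|L_A|=\PP(V^\vee).
\]
Let $x\in X_A$ be generic, so that $f_A$ is \'etale at $x$ and $Y_A$ is smooth at $f_A(x)$. We have just seen that there is a $y\in X'$ such that $\theta$ vanishes to order at least $2$ at $(x,y)$. The hyperplane $\theta(\cdot,y)$ is then tangent to $Y_A$ at $f_A(x)$. Thus $Y'$ contains the projective dual of $Y_A$, which is the sextic $Y_{A^\bot}$. Therefore $Y'=Y_{A^\bot}$.

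The natural double cover is determined by the sextic, since over the smooth locus it is the universal cover. Hence $X'\cong X_{A^\bot}$ over $\PP(V^\vee)$, and Item~(4) follows. In particular~(\ref{erre}) gives~(\ref{ogrady}) for generic $A$, and by continuity for all $A\in\mathbb{LG}(\wedge^3V)^{00}$.\qed

\end{document}
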